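\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}
\newcommand{\pf}{\noindent {\bf Proof: }}
\newcommand{\bl}[1]{\langle #1\rangle}
\newcommand{\Lev}{\mathrm{Level}}
\newcommand{\Suc}{\mathrm{Next}}
\newcommand{\Bad}{\mathrm{Bad}}

\begin{document}
\title{Pattern avoidability on $k$ letters is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove, for every fixed $k\ge 2$, that no algorithm decides whether a given pattern is avoidable on $k$ letters, and that some pattern avoidable on $k$ letters is avoided by no morphic word on $k$ letters.
\end{abstract}

\section{Introduction}

A {\bf pattern} is a non-empty word whose letters are called variables. A word {\bf encounters} the pattern $p$ if it has a factor $h(p)$ with $h$ a non-erasing morphism, and otherwise it {\bf avoids} $p$. The pattern is {\bf $k$-avoidable} if some infinite word on $k$ letters avoids it. Our subject is this decision problem:
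\begin{quote}
\it Given a pattern $p$ and an integer $k\ge 2$, determine whether $p$ is $k$-avoidable.
\end{quote}
Bean, Ehrenfeucht and McNulty \cite{bem} and Zimin \cite{zimin} showed how to decide whether a pattern is $k$-avoidable for {\it some} $k$. When $k$ is prescribed, answers are known for special classes. For instance, the patterns with at most three variables were classified by Cassaigne \cite{cassaigne} and Ochem \cite{ochem}. Whether there is a general algorithm is asked in Currie's problem lists \cite{currie93,currie05}; see also \cite[Question~1.1.03.1]{neraud} and \cite[Section~5.3]{fici}.

Avoidability is usually established by exhibiting a morphic word, and there are algorithms for checking a candidate. Mignosi and S\'e\'ebold \cite{mignosi} gave one for powers, and Cassaigne \cite{cassaigne2} gave one for patterns under a circularity hypothesis. Currie and Rampersad \cite{cr} gave one for Abelian powers, later extended by Rao and Rosenfeld \cite{rao}, and proposed using it to search through morphisms. For ordinary patterns, Cassaigne \cite{cassaigne} conjectured that such a search always has something to find (see also \cite[Conjecture~1.1.03.5]{neraud}):
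\begin{quote}
\it Every $k$-avoidable pattern is avoided by a morphic word on $k$ letters.
\end{quote}

Here we show that the decision problem is undecidable for each fixed $k\ge2$ (Theorem~\ref{main}), and that the conjecture fails for each $k\ge2$ (Theorem~\ref{nonmorphic}). We record the run of a counter machine in an infinite word, and list finitely many ways in which a word can fail to be such a record. The main difficulty is to turn the list into one pattern without constants. The constructions which do this are not faithful on all words. They preserve occurrences in every recurrent word, and they create no false occurrences in certain ``rigid'' words, which is all that the reduction needs.

Several ingredients have precedents. Jiang, Salomaa, Salomaa and Yu \cite{jiang} described the faulty computations of a counter machine by a pattern with constants, to show that inclusion of pattern languages is undecidable. In a free monoid, a disjunction of word equations can be replaced by one equation \cite{kmp}, using constants and repetitions which are not available to us. Word equations whose variables range over the factors of a given word are studied in \cite{fp}. Joining several words into one pattern by isolated variables is Cassaigne's device of ``formulas'' \cite{cassaigne}. Words in which a long factor determines its position modulo a large number are a classical tool for avoiding patterns \cite{bmt,zimin}.

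\section{Preliminaries}

General background may be found in \cite{as,lothaire}. Throughout, $\Sigma$ is a fixed alphabet with $k\ge2$ letters, and $\epsilon$ is the empty word. We write $y\preceq z$ if $y$ is a prefix of $z$. A {\bf mismatch} between two words is a place, counted from the left, at which both have a letter and the letters differ. Permutations of $\Sigma$ act on words letter by letter, and do not change which patterns are avoided. A {\bf morphic word} is an infinite word $\varphi(\mu^\omega(a))$, where $\varphi$ and $\mu$ are morphisms and $\mu^\omega(a)$ is the fixed point obtained by iterating $\mu$ on a letter $a$.

An infinite word is {\bf recurrent} if each of its factors occurs infinitely often. For every infinite word $x$ over $\Sigma$ there is a recurrent word all of whose factors are factors of $x$ \cite[Chapter~1]{lothaire}. If $y_1,\ldots,y_r$ are factors of a recurrent word, then
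\begin{equation}\label{rec}
z_0y_1z_1y_2\cdots y_rz_r\mbox{ is a factor, for some non-empty }z_0,\ldots,z_r.
\end{equation}

A {\bf machine} has a finite set $Q$ of states, an initial state, and two counters which hold non-negative integers and start at $0$. For each state, and each outcome of testing the two counters for zero, it has exactly one {\bf instruction}. This names the next state and adds $-1$, $0$ or $1$ to each counter, never decreasing a zero counter. A machine thus has one infinite run
$$(q_j,c_j,d_j),\qquad j=0,1,2,\ldots$$
By Minsky's theorem \cite{minsky}, it is undecidable whether the run of a given machine contains a given state. We always assume that the first two steps leave the counters at $0$, as can be arranged by adding two states. Then
\begin{equation}\label{small}
c_j,\ d_j,\ c_{j+1},\ d_{j+1}<j\qquad\mbox{for all }j\ge1.
\end{equation}

\section{Systems and rigid words}

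A {\bf system} is a finite non-empty set of equations $\alpha=\beta$, where $\alpha$ and $\beta$ are non-empty words in variables. A {\bf solution} in an infinite word $x$ is a non-erasing morphism $h$ such that, for each equation, $h(\alpha)$ and $h(\beta)$ are the same factor of $x$. If there is a solution, then $x$ {\bf realizes} the system. In particular, $x$ realizes $\{p=p\}$ exactly when it encounters $p$.

Let $D\ge4$ be an integer. An infinite word is {\bf $D$-rigid} if every factor $V$ with $|V|\ge D$ has the following properties.
\begin{itemize}
\item[(R1)] The positions at which $V$ occurs are all congruent modulo some integer greater than $|V|/4$.
\item[(R2)] If $VY$ and $VY'$ are factors and $|Y|=|Y'|\le|V|/4$, then $Y$ and $Y'$ have at most $D$ mismatches.
\end{itemize}

Let $\alpha_1,\ldots,\alpha_r$ be non-empty words in variables. A {\bf padding} of them is a word
$$K=\beta_1z_1\beta_2z_2\cdots\beta_{rD}z_{rD},$$
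where the list $\beta_1,\ldots,\beta_{rD}$ consists of $D$ copies of each $\alpha_i$, and the $z_j$ are distinct new variables. Every non-erasing $h$ satisfies
$$|h(K)|\ge D\qquad\mbox{and}\qquad |h(\alpha_i)|\le|h(K)|/4\quad\mbox{for all }i.$$
If all the $h(\alpha_i)$ are factors of a recurrent word, then by (\ref{rec}) the $h(z_j)$ can be chosen so that $h(K)$ is a factor.

\begin{lemma}\label{equation} (Equation Lemma)
Given $D$ and a system $S$, one can compute a pattern $p$ such that
\begin{itemize}
\item[(a)] every recurrent word which realizes $S$ encounters $p$;
\item[(b)] every $D$-rigid word which encounters $p$ realizes $S$.
\end{itemize}
\end{lemma}
\pf For each equation $\alpha=\beta$ of $S$, take new variables $y_0,\ldots,y_D,u$ and put
$$Y=\alpha y_0\alpha y_1\cdots\alpha y_D,\qquad Y'=\beta y_0\beta y_1\cdots\beta y_D.$$
Let $V$ be a padding of $Y,Y'$, and form the two words $VYuV$ and $VY'uV$. To obtain $p$, write all these words in a row, for all the equations, with a new variable between each word and the next.

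(a) Let $h$ be a solution in a recurrent word. Using (\ref{rec}), choose the images of the $y_i$ so that $h(Y)=h(Y')$ is a factor. Choose the images of the new variables of $V$ so that $h(VY)$ is a factor, and then the image of $u$ so that $h(VYuV)=h(VY'uV)$ is a factor. Finally choose the images of the separating variables so that $h(p)$ is a factor.

(b) Let $h(p)$ be a factor of a $D$-rigid word, and consider one equation. By (R1), both $|h(VYu)|$ and $|h(VY'u)|$ are multiples of an integer greater than $|h(V)|/4$. That integer exceeds $|h(Y)|$ and $|h(Y')|$, so these two lengths are equal. Hence $|h(\alpha)|=|h(\beta)|$. A mismatch between $h(\alpha)$ and $h(\beta)$ would now give $D+1$ mismatches between $h(Y)$ and $h(Y')$, contrary to (R2). Thus $h(\alpha)=h(\beta)$, and this word is a factor. $\Box$

\begin{lemma}\label{or} (Disjunction Lemma)
Given $D$ and systems $S_1,\ldots,S_N$, one can compute a system $S$ such that
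\begin{itemize}
\item[(a)] every recurrent word which realizes some $S_i$ realizes $S$;
\item[(b)] every $D$-rigid word which realizes $S$ realizes some $S_i$.
\end{itemize}
\end{lemma}
\pf Rename variables so that no two of the systems share one, and read the index $i$ modulo $N$. For each occurrence $o$ of a variable in an equation of some $S_i$, let $s_o$ denote the variable which occurs there, and take new variables $x_o,r_o,u_o,u'_o$. Let $K_i$ be a padding of all the $s_o$ and $x_o$ with $o$ in $S_i$. The system $S$ consists, for every $i$, of
\begin{itemize}
\item[(i)] the equations of $S_i$, with each occurrence $o$ replaced by $x_o$;
\item[(ii)] the equations $x_or_oK_{i-1}u_o=s_or_oK_{i-1}u'_o$, for $o$ in $S_i$.
\end{itemize}
Each $x_o$ appears only once in the equations (i).

(a) By cyclic symmetry, assume that $h$ is a solution of $S_N$ in the recurrent word $x$. Put $h(x_o)=h(s_o)$ for $o$ in $S_N$. This satisfies (i) for $S_N$. Extend $h$ so that $h(K_0)=h(K_N)$ is a factor.

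Now treat $i=1,\ldots,N-1$ in turn, supposing that $h(K_{i-1})$ is already a factor. Choose non-empty words $r,y$ such that
$$Z=RyR\mbox{ is a factor, where }R=r\,h(K_{i-1}).$$
Put $h(r_o)=r$ and $h(s_o)=Ry$ for all $o$ in $S_i$, so that $h(s_or_oK_{i-1})=Z$.

Consider an equation of $S_i$ whose sides have lengths $a$ and $b$. Choose $a+b$ non-overlapping occurrences of $Z$ in $x$, starting at positions $t_1<\cdots<t_{a+b}$. The factor which starts at $t_1$ and ends just before $t_{a+b}$ can be cut into $a$ non-empty pieces at some of these positions, and likewise into $b$ pieces. Take the pieces as the images of the $x_o$ on the two sides. This satisfies (i). Moreover, each $h(x_o)$ begins with $Z$, and $h(x_o)R=h(x_or_oK_{i-1})$ is a factor. Let $h(u_o)$ be a letter which follows this factor in $x$, and define $h(u'_o)$ by $h(x_o)Rh(u_o)=Zh(u'_o)$. This satisfies (ii). Once all equations of $S_i$ have been treated, extend $h$ so that $h(K_i)$ is a factor.

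It remains to satisfy (ii) for $o$ in $S_N$. Here $h(x_o)=h(s_o)$. By (\ref{rec}) we can choose $h(r_o)$ and $h(u_o)=h(u'_o)$ so that $h(s_or_oK_{N-1}u_o)$ is a factor.

(b) Let $h$ be a solution of $S$ in a $D$-rigid word, and choose $i$ with $|h(K_i)|$ least. Let $o$ be in $S_i$. By (ii), there are occurrences of $h(K_{i-1})$ whose positions differ by
$$\bigl||h(x_o)|-|h(s_o)|\bigr|\le|h(K_i)|/4\le|h(K_{i-1})|/4.$$
By (R1) this difference is $0$. Since $h(x_o)$ and $h(s_o)$ are prefixes of the same word, they are equal. The equations (i) now say that $h$ is a solution of $S_i$. $\Box$

\section{The word of a machine}

Fix a machine $M$ with run $(q_j,c_j,d_j)$. Put
$$B=5k+2\ge12,\qquad \Gamma=\{1,2,3,5,6,\ldots,B-1\}\cup\{\star\}\cup Q,$$
where the union is disjoint. We first encode each $a\in\Gamma$ by a word $\bl a$ over $\Sigma$, called a {\bf block}.

\begin{lemma}\label{blocks}
One can compute an integer $\lambda\ge2$ and blocks $\bl a$ of length $n=\lambda^3$ with the following properties.
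\begin{itemize}
\item[(B1)] If a permutation $\pi$ of $\Sigma$ carries the factor of length $\lambda$ at offset $i$ in $\bl a$ to the factor at offset $i'$ in $\bl{a'}$, then $a=a'$, $i=i'$ and $\pi$ is the identity.
\item[(B2)] Let $F\ne\Sigma$ be a set of at most $k$ non-empty words, each shorter than $3\lambda$. The {\bf core} of a block, obtained by deleting $\lambda$ letters from each end, is never a factor of a word of $F^*$.
\end{itemize}
\end{lemma}
\pf Both properties can be tested, so it is enough to prove existence. Choose all letters of all blocks independently and uniformly.

If $(a,i)\ne(a',i')$, the coincidence in (B1) has probability $k^{-\lambda}$. This remains true when the two factors overlap, since from left to right each of the $\lambda$ required equalities involves a new letter. If $(a,i)=(a',i')$ and $\pi$ is not the identity, the probability is at most $(1-2/k)^\lambda$. So (B1) fails with probability at most $k!\,(|\Gamma|n)^2(1-1/k)^\lambda$.

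There are at most $k^{3k\lambda}$ sets $F$ as in (B2). Each contains at most $k-1$ single letters, so
$$\sum_{y\in F}k^{-|y|}\le\theta,\qquad\mbox{where }\theta=\frac{k-1}{k}+\frac1{k^2}<1.$$
If a core is a factor of a word of $F^*$, then after deleting fewer than $3\lambda$ letters it begins with a product of $r=\lfloor(n-5\lambda)/(3\lambda)\rfloor$ words of $F$. So (B2) fails with probability at most $|\Gamma|k^{3k\lambda}\cdot3\lambda\theta^r$. Since $r$ grows like $\lambda^2/3$, both bounds tend to $0$ as $\lambda\to\infty$. $\Box$

\medskip
The blocks are distinct by (B1), and each contains every letter of $\Sigma$ by (B2). They also have this property:
\begin{itemize}
\item[(B3)] Let $|y|\ge3\lambda$. If $y$ occurs at offset $i$ in a product of blocks, and $\pi(y)$ occurs at offset $i'$ in a product of blocks, then $\pi$ is the identity and $i\equiv i'\pmod n$.
\end{itemize}
Indeed, $3\lambda\le n$, so each of the two occurrences puts at most one block boundary inside the prefix of $y$ of length $3\lambda$. Some factor of length $\lambda$ crosses neither boundary, and (B1) applies to it.

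Write an integer $t\ge1$ in base $B$, the digit in {\bf place} $i$ being the coefficient of $B^i$. Let $a$ be the lowest non-zero digit and $i$ its place. Let $a'$ be the next non-zero digit, if there is one, and $j$ its place. Define
$$v(t)=\left\{\begin{array}{ll}
q_i&\mbox{if }a=4,\\
\star&\mbox{if }a=1,\ a'=2\mbox{ and }c_j=i,\\
\star&\mbox{if }a=1,\ a'=3\mbox{ and }d_j=i,\\
a&\mbox{otherwise.}
\end{array}\right.$$
In every case $v(t)$ determines $a$. The {\bf word of the machine} is
$$w=\bl{v(1)}\bl{v(2)}\bl{v(3)}\cdots.$$
We call $\bl{v(t)}$ {\bf block $t$}, and we number the positions of $w$ so that block $t$ starts at position $tn$.

For $j,s\ge0$, let $W_{j,s}$ be the product of the blocks $t$ with $sB^j<t<(s+1)B^j$. Put $X_j=W_{j,0}$, so that $X_0=\epsilon$. If $c<j$, then $X_j=X_c\bl1R$ for some $R$, and we write
$$X_j^{[c]}=X_c\bl\star R.$$

\begin{lemma}\label{structure}
Let $s\ge1$, and let the lowest non-zero digit of $sB^j$ be $a$, in place $J$. Then
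$$W_{j,s}=\left\{\begin{array}{ll}
X_j^{[c_J]}&\mbox{if }a=2\mbox{ and }c_J<j,\\
X_j^{[d_J]}&\mbox{if }a=3\mbox{ and }d_J<j,\\
X_j&\mbox{otherwise.}
\end{array}\right.$$
\end{lemma}
\pf Let $0<t<B^j$. The numbers $t$ and $sB^j+t$ have the same digits in all places below $j$. Hence $v(t)=v(sB^j+t)$, except possibly when $t=B^i$ for some $i<j$. In that case $v(t)=1$, while $v(sB^j+t)$ is $\star$ if $a=2$ and $c_J=i$, or if $a=3$ and $d_J=i$, and is $1$ otherwise. $\Box$

\medskip
For a state $q$ and words $X,Y,Z$, put
$$\tau_q(X,Y,Z)=X\bl2Y\bl3Z\bl qX\bl5X\bl6X\cdots\bl{B-1}X.$$
Let $T_0=\tau_{q_0}(\epsilon,\epsilon,\epsilon)$, and for $j\ge1$ let
$$T_j=\tau_{q_j}\bigl(X_j,X_j^{[c_j]},X_j^{[d_j]}\bigr).$$
This word records the configuration of $M$ at time $j$. Lemma~\ref{structure} and (\ref{small}) give two facts, valid for all $j\ge0$.
\begin{itemize}
\item[(W1)] We have $X_{j+1}=X_j\bl1T_j$, and every $W_{j+1,s}$ ends with $T_j$.
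\item[(W2)] For $s\ge1$, block $sB^j$ followed by $W_{j,s}$ has at most $2n$ mismatches with $\bl1X_j$.
\end{itemize}

For a word $V$, let $\rho(V)$ be the least number of the form $nB^e$, $e\ge0$, which exceeds $|V|/4$.

\begin{lemma}\label{rigid} (Rigidity Lemma)
If $|V|\ge3\lambda$, then the positions at which $V$ occurs in $w$ are congruent modulo $\rho(V)$. Moreover, $w$ is $8n$-rigid.
\end{lemma}
\pf We first show that
\begin{equation}\label{repeat}
\begin{array}{c}
\mbox{if $v$ has equal factors of length $\ell$ at distance $bB^e$,}\\
\mbox{where $B$ does not divide $b$, then $\ell<3B^e$.}
\end{array}
\end{equation}
Otherwise the first factor covers the indices $sB^e$ for three consecutive values of $s$. For one of these values, neither $s$ nor $s+b$ is divisible by $B$. The lowest non-zero digits of $sB^e$ and $(s+b)B^e$ then differ, so $v(sB^e)\ne v((s+b)B^e)$. This proves (\ref{repeat}).

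By (B3), the distance between two distinct occurrences of $V$ has the form $nbB^e$ with $b$ not divisible by $B$. By (\ref{repeat}), each occurrence contains at most $3B^e-1$ whole blocks. Hence $|V|<(3B^e+1)n\le4nB^e$, and so $\rho(V)$ divides $nB^e$. This proves the first statement, and with it (R1).

For (R2), let $\rho(V)=nB^e$, and compare $w$ with the periodic word $(\bl1X_e)^\omega$, numbered from position $0$. By (W2) they differ in at most $2n$ positions of each period. The words $Y$ and $Y'$ in (R2) occur at positions congruent modulo the period, and each meets at most two periods. They therefore have at most $8n$ mismatches. $\Box$

\begin{lemma}\label{level} (Level Lemma)
Consider an occurrence in $w$ of a word
$$\bl5X\bl6X\bl7X\bl8.$$
Then $X=X_j$ for some $j\ge0$, and the occurrence begins with a block $t$ such that $t\equiv5B^j\pmod{B^{j+1}}$.
\end{lemma}
\pf By (B3), the four displayed blocks are blocks $t$, $t+d$, $t+2d$, $t+3d$ of $w$, for some $t,d\ge1$. Write $d=bB^j$ with $b$ not divisible by $B$. The word $X$ consists of $d-1$ blocks and is repeated $d$ blocks later, so $b\le3$ by (\ref{repeat}).

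The numbers $t$ and $t+d$ have different lowest non-zero digits, so $t=sB^j$ for some integer $s$. Since $3b<B$, at most one of $s,s+b,s+2b,s+3b$ is divisible by $B$. Hence, for $i=0$ or $i=2$,
$$s+ib\equiv5+i\quad\mbox{and}\quad s+(i+1)b\equiv6+i\pmod B.$$
It follows that $b=1$ and $s\equiv5\pmod B$. By Lemma~\ref{structure}, $X=W_{j,s}=X_j$. $\Box$

\medskip
The next lemma will let variables play the part of constants. Put $H=2nB^2$ and $m=H^k$.

\begin{lemma}\label{letter} (Letter Lemma)
Let $u\in\Sigma^m$, and let $h:\Sigma^*\to\Sigma^*$ be a non-erasing morphism such that $h(u)$ is a factor of $w$. Then $h$ permutes $\Sigma$.
\end{lemma}
\pf We claim that $u$ has a non-empty factor $u'$ with $|h(u')|\ge HL$, where $L$ is the greatest length of the image of a letter of $u'$. Consider a factor of length at least $H^i$ with at most $i$ distinct letters, and choose one of its letters with a longest image. If this letter occurs at least $H$ times, as it must when $i=1$, we are done. Otherwise its occurrences separate the factor into at most $H$ pieces, one of which has length at least $H^{i-1}$ and at most $i-1$ distinct letters. The claim follows by descending from $i=k$.

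Let $e\ge0$ be least with $nB^e>L/4$. Then $nB^e\le nBL$, so $|h(u')|\ge2nB^{e+1}$. Fix an occurrence of $h(u')$ in $w$. For some $s$ it contains the blocks
$$t_a=sB^{e+1}+aB^e,\qquad 1\le a\le B-1,$$
and the letters $v(t_a)$ are distinct. The occurrence is divided into images of letters, which we call tiles.

Suppose that $h(\Sigma)\ne\Sigma$. Apply (B2) to the words of $h(\Sigma)$ shorter than $3\lambda$. It shows that the core of block $t_a$ meets a tile $V$ with $|V|\ge3\lambda$. This tile overlaps the block in at least $\lambda$ letters. Let $\delta$ be the starting position of the block minus that of the tile. By (B1), the word $V$ and the integer $\delta$ together determine $v(t_a)$.

There are at most $k$ possible words $V$. Since $|V|\le L$, the number $\rho(V)$ divides $nB^e$, and hence divides the starting position of block $t_a$. By Lemma~\ref{rigid}, $V$ therefore determines $\delta$ modulo $\rho(V)$. Also $-n<\delta<|V|$ and $n+|V|<5\rho(V)$, so each $V$ allows at most five values of $\delta$. Thus $B-1\le5k$, contrary to the choice of $B$. $\Box$

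\section{Conditions}

A {\bf term} is a possibly empty word in variables and letters of $\Sigma$. A {\bf condition} is a finite combination, using ``and'' and ``or'', of statements $\alpha\preceq\beta$ with $\alpha,\beta$ terms. An infinite word $x$ {\bf satisfies} a condition if the condition becomes true when suitable factors of $x$, possibly empty, are substituted for its variables. The values of the terms themselves need not be factors.

Conditions can express that two terms are equal, and that a variable is empty or is non-empty. They can express that $\alpha$ is a factor, by equating $\alpha$ with a new variable. Auxiliary variables of this kind are always taken to be new.

We keep the machine $M$ and its word $w$ from the previous section.

\begin{lemma}\label{translation} (Translation Lemma)
Given $M$ and a condition $\Phi$, one can compute a pattern $p$ such that
\begin{itemize}
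\item[(a)] if $w$ does not satisfy $\Phi$, then $w$ avoids $p$;
\item[(b)] if a recurrent word $x$ over $\Sigma$ avoids $p$, then for some permutation $\pi$ of $\Sigma$ the word $\pi(x)$ does not satisfy $\Phi$.
\end{itemize}
\end{lemma}
\pf We first simplify $\Phi$, preserving its meaning in infinite words which contain every letter of $\Sigma$. Consider a statement $\alpha_1\cdots\alpha_r\preceq\beta_1\cdots\beta_s$, where each $\alpha_i$ and $\beta_j$ is a single variable or letter. If it holds, cut the value of the right side at the ends of all the $\alpha_i$ and all the $\beta_j$. This gives at most $r+s$ pieces, each of which is a factor, and every $\alpha_i$ and $\beta_j$ is a product of consecutive pieces. There are finitely many ways in which the two sequences of cuts can interleave. So the statement can be replaced by a finite disjunction of conjunctions of equations
$$\xi=z_az_{a+1}\cdots z_b,$$
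where $\xi$ is a single variable or letter and the right side is a possibly empty product of new variables. When such an equation holds, its common value is a factor.

Put the resulting condition in disjunctive normal form, and split each conjunction into cases according to which variables are empty. Erase those variables, drop the equations $\epsilon=\epsilon$, and discard every case containing an equation with exactly one empty side. We obtain finite sets of equations $E_1,\ldots,E_N$ with the following property. An infinite word containing every letter satisfies $\Phi$ if and only if some $E_i$ has a solution in it which fixes each letter of $\Sigma$.

From now on, regard the letters of $\Sigma$ in these equations as variables. Let $\cal L$ be the set of factors of length $m$ of products of blocks. Form the following systems:
\begin{itemize}
\item[(I)] $\{u=u\}$, for each $u\in\Sigma^m$ such that no permutation of $\Sigma$ carries $u$ into $\cal L$;
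\item[(II)] $E_i\cup\{u=u\}$, for each $i$ and each $u\in\cal L$.
\end{itemize}
Each word of $\cal L$ contains a whole block, and hence every letter. In particular the list (I) is non-empty. Apply Lemma~\ref{or} to all these systems, and then Lemma~\ref{equation}, both with $D=8n$. Let $p$ be the resulting pattern.

(a) Suppose that $w$ encounters $p$. Since $w$ is $D$-rigid, one of the systems has a solution $h$ in $w$. By Lemma~\ref{letter}, $h$ permutes $\Sigma$. Since $h(u)\in\cal L$, the system is of type (II), and by (B3) the permutation is the identity. Hence $w$ satisfies $\Phi$.

(b) The word $x$ realizes none of the systems, and the same is true of its images under permutations. By (I), some $\pi(x)$ has a prefix $u\in\cal L$, and so contains every letter. If $\pi(x)$ satisfied $\Phi$, it would realize one of the systems $E_i\cup\{u=u\}$. $\Box$

\begin{lemma}\label{simulation} (Simulation Lemma)
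Given $M$, one can compute a condition $\Phi_M$ such that
\begin{itemize}
\item[(a)] $w$ does not satisfy $\Phi_M$;
\item[(b)] every infinite word over $\Sigma$ which does not satisfy $\Phi_M$ contains all the factors of $w$.
\end{itemize}
\end{lemma}
\pf The condition will say that $T_1$ is missing from a long factor, or that some $T_j$ is not followed in the expected way by $T_{j+1}$. Put $E=2nB$. We use three abbreviations.

First, $\Lev(X)$ says that $\bl5X\bl6X\bl7X\bl8$ is a factor.

Second, $\Suc(P,P')$ says that $P'$ and $P(\bl1P)^{B-1}$ have the same length and at most $E$ mismatches. It is the disjunction, over $0\le r\le E$ and letters $a_i,b_i\in\Sigma$, of
$$P'=A_0a_1A_1\cdots a_rA_r\quad\mbox{and}\quad P(\bl1P)^{B-1}=A_0b_1A_1\cdots b_rA_r.$$
The new variables $A_i$ stand for factors of $P'$, so they are available whenever $P'$ is a factor. By (W2) and a comparison of lengths, $\Suc(X_c,X_{c'})$ holds exactly when $c'=c+1$.

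Third, for a variable $U$ and terms $\alpha,\beta$, the condition $\Bad(U,\alpha,\beta)$ says that $U$ and $\alpha\beta$ have more than $E$ mismatches, or have a mismatch located in $\beta$. It is the disjunction, over $1\le r\le E+1$ and letters $a_i\ne b_i$, of
$$A_1a_1\cdots A_ra_r\preceq U\quad\mbox{and}\quad A_1b_1\cdots A_rb_r\preceq\alpha\beta,$$
with the extra requirement $\alpha\preceq A_1b_1\cdots A_{r-1}b_{r-1}A_r$ when $r\le E$. Here the $A_i$ stand for factors of $U$.

Let $\Phi_0$ say that some word of length $2nB^2$ not containing $T_1$ is a factor. This is a finite disjunction.

Now take an instruction $I$ of $M$, leading from state $q$ to state $q'$. With variables $X$, $U$ and $P_i,R_i,P'_i,R'_i$ for $i=1,2$, define the terms
\begin{eqnarray*}
T&=&\tau_q\bigl(X,\ P_1\bl\star R_1,\ P_2\bl\star R_2\bigr),\\
X'&=&X\bl1T,\\
T'&=&\tau_{q'}\bigl(X',\ P'_1\bl\star R'_1\bl1T,\ P'_2\bl\star R'_2\bl1T\bigr).
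\end{eqnarray*}
Let $\Phi_I$ be the conjunction of the following, where $i=1,2$.
\begin{enumerate}
\item $\Lev(X)$, $\Lev(P_i)$, $\Lev(P'_i)$, and $X=P_i\bl1R_i=P'_i\bl1R'_i$.
\item $P_i$ is empty if $I$ requires counter $i$ to be zero, and non-empty otherwise.
\item $\Suc(P_i,P'_i)$, or $P'_i=P_i$, or $\Suc(P'_i,P_i)$, according as $I$ adds $1$, $0$ or $-1$ to counter $i$.
\item $TU$ is a factor.
\item $\Bad\bigl(U,(\bl1X')^f\bl1,T'\bigr)$ for every $f$ with $0\le f<B$.
\end{enumerate}
Let $\Phi_M$ be the disjunction of $\Phi_0$ and all the $\Phi_I$.

(a) Every factor of $w$ of length $2nB^2$ contains some $W_{2,s}$, and hence $T_1$. So $w$ does not satisfy $\Phi_0$.

Suppose that $w$ satisfies $\Phi_I$. By item 1 and Lemma~\ref{level}, the values of $X,P_1,P_2,P'_1,P'_2$ are $X_j,X_c,X_d,X_{c'},X_{d'}$ for some $j$ and some $c,d,c',d'<j$. Thus $T=\tau_q(X_j,X_j^{[c]},X_j^{[d]})$, which has the same length as $T_j$. Fix an occurrence of $TU$. Lemma~\ref{level}, applied inside $T$, shows that $T$ ends just before block $sB^{j+1}$ for some $s\ge1$. By (W1), $T=T_j$, and so $(q,c,d)=(q_j,c_j,d_j)$.

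By item 2, $I$ is the instruction executed at time $j$. By item 3, $(q',c',d')$ is the configuration at time $j+1$. Therefore $X'=X_{j+1}$ and $T'=T_{j+1}$.

Choose $f$ with $0\le f<B$ and $s+f\equiv1\pmod B$. The word $U$ starts at block $sB^{j+1}$. By (W2), the product of the blocks from $sB^{j+1}$ to $(s+f)B^{j+1}$ inclusive has at most $2nf+n\le E$ mismatches with $(\bl1X_{j+1})^f\bl1$, which has the same length. By (W1), applied to $W_{j+2,(s+f-1)/B}$, these blocks are followed immediately by $T_{j+1}$. Hence item 5 fails for this $f$, a contradiction.

(b) Suppose that $x$ does not satisfy $\Phi_M$. We show by induction that it contains $T_j$ for all $j\ge1$. It contains $T_1$ because it does not satisfy $\Phi_0$.

Suppose that $x$ contains $T_j$. Then it contains $X_j$, and so by (W1) it contains $T_i$ for all $i\le j$. Hence $\Lev(X_i)$ holds in $x$ for all $i\le j$. Let $I$ be the instruction executed at time $j$. Put
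$$X=X_j,\quad P_1=X_{c_j},\quad P_2=X_{d_j},\quad P'_1=X_{c_{j+1}},\quad P'_2=X_{d_{j+1}}.$$
By (\ref{small}) there are suffixes $R_i,R'_i$ of $X_j$ satisfying item 1. Items 2 and 3 hold, and we have $T=T_j$ and $T'=T_{j+1}$. Let $U$ be a word which follows an occurrence of $T_j$ in $x$ and is longer than $(\bl1X')^B\bl1T'$. Then item 4 holds.

Since $x$ does not satisfy $\Phi_I$, item 5 fails for some $f$. For this $f$, the words $U$ and $(\bl1X')^f\bl1T'$ have no mismatch in $T'$. Thus $U$ contains $T_{j+1}$, which completes the induction.

Each $T_j$ contains the prefix $X_j$ of $w$, so $x$ contains every factor of $w$. $\Box$

\section{Undecidability}
\subsection{Main Theorem}

\begin{theorem}\label{main}
Let $k\ge2$ be fixed. It is undecidable whether a given pattern is $k$-avoidable. More precisely, the set of $k$-avoidable patterns is $\Pi^0_1$-complete.
\end{theorem}
\pf Let a machine $M$ and one of its states $q$ be given, and let $w$ be the word of $M$. By (B3) and the definition of $v$, the block $\bl q$ is a factor of $w$ exactly when $q$ occurs in the run of $M$. Let $\Phi$ be the condition
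\begin{center}
$\Phi_M$, \ or \ $\bl q$ is a factor,
\end{center}
and compute the pattern $p$ which Lemma~\ref{translation} gives for $\Phi$.

If $q$ does not occur in the run, then $w$ does not satisfy $\Phi$, by Lemma~\ref{simulation}(a). Hence $w$ avoids $p$, and $p$ is $k$-avoidable.

Conversely, suppose that $p$ is $k$-avoidable. Then some recurrent word over $\Sigma$ avoids $p$. By Lemma~\ref{translation}(b), some infinite word $x$ over $\Sigma$ does not satisfy $\Phi$. This word does not contain $\bl q$, but by Lemma~\ref{simulation}(b) it contains all the factors of $w$. So $q$ does not occur in the run.

We have reduced the complement of the halting problem to $k$-avoidability. Finally, by K\"onig's lemma a pattern is $k$-avoidable exactly when, for every $\ell$, some word of $\Sigma^\ell$ avoids it. This is a $\Pi^0_1$ statement. $\Box$

\begin{remark}
It follows that the least $k$ for which an avoidable pattern is $k$-avoidable cannot be computed from the pattern. Also, among patterns $p$ which are not $2$-avoidable, the length of the longest binary word avoiding $p$ is not bounded by any computable function of $|p|$.
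\end{remark}

\section{Example}

Consider the machine $M$ which, after its two idle steps, repeats the following forever. It moves the contents of the second counter to the first, one unit at a time. It then adds $1$ to the first counter, and moves the contents of the first counter to the second, one unit at a time. In the run of $M$, the first counter takes every non-negative value infinitely often.

Let $w$ be the word of $M$, and let $p$ be the pattern which Lemma~\ref{translation} gives for $\Phi_M$.

\begin{theorem}\label{nonmorphic}
The pattern $p$ is $k$-avoidable, but no morphic word on $k$ letters avoids it.
\end{theorem}
\pf The word $w$ avoids $p$ by Lemmas~\ref{translation}(a) and \ref{simulation}(a). Suppose that a morphic word $x$ over $\Sigma$ avoids $p$. Apply Lemmas~\ref{translation}(b) and \ref{simulation}(b) to a recurrent word whose factors are factors of $x$. After permuting the letters of $x$, we find that every factor of $w$ is a factor of $x$.

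By a theorem of Cobham \cite[Corollary~7.7.5]{as}, we can write $x=\varphi(y)$ with $y=\mu^\omega(a)$, where $\mu$ is a non-erasing morphism on an alphabet $A$ and $\varphi$ maps letters to letters. Call $b\in A$ growing if $|\mu^i(b)|\to\infty$. Ehrenfeucht and Rozenberg \cite{er} proved that if $y$ has arbitrarily long factors without growing letters, then $y$ contains arbitrarily high powers of non-empty words. In that case $x$ would contain a $|p|$-th power, and so would encounter $p$. Hence there is a $K$ such that every factor of $y$ of length $K$ contains a growing letter.

Put $r=|A|^{2K}$ and $C=4r+1$. The words
$$F_c=\bl2X_C^{[c]},\qquad0\le c<C,$$
are distinct and have length $L=nB^C$. Choose $i$ such that $|\mu^i(b)|\ge L$ for every growing letter $b$. Write $y=y_1y_2\cdots$ with $|y_t|=K$. Then $x$ is the product of the words $\varphi(\mu^i(y_t))$, each of length at least $L$. Call the words $\varphi(\mu^i(y_ty_{t+1}))$ tiles. There are at most $r$ distinct tiles, and every occurrence in $x$ of a word of length $L$ lies inside an occurrence of a tile. Let $\Lambda$ be the greatest length of a tile.

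Given $c<C$, choose $J\ge C$ with $c_J=c$ and $B^J\ge\Lambda$. By Lemma~\ref{structure}, $F_c$ occurs in $w$ at position $2nB^J$. This occurrence, extended by $\Lambda$ letters on each side, is a factor of $x$. It therefore lies inside an occurrence in $w$ of some tile $V$.

We have $|V|\ge3\lambda$, and $\rho(V)$ divides $2nB^J$. By Lemma~\ref{rigid}, the offset of $F_c$ in $V$ lies in a residue class modulo $\rho(V)$ which depends only on $V$. Since $|V|<4\rho(V)$, each tile allows at most four offsets. The tile and the offset determine $F_c$, so $C\le4r$. This is a contradiction. $\Box$

\section{Future work}

We have not settled the corresponding problem for Abelian avoidance on a prescribed alphabet \cite[Section~5.3]{fici}. One half of our reduction carries over, since an ordinary occurrence of a pattern is also an Abelian one. The other half would require versions of (R1) and (R2) for factors which are only anagrams of each other. The bounds on templates in \cite{cr,rao} control such factors in fixed points of morphisms, and may be a useful starting point.

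The patterns constructed here are very large. It would be interesting to find a short pattern with the property in Theorem~\ref{nonmorphic}, and to know whether the least alphabet size on which a pattern is avoidable can be computed to within a constant factor.

\end{document}
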